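\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OF}{\mathcal{O}_F}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Fr}{\mathrm{Fr}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Frobenius traces near the Weil bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

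\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a number field. We prove unconditionally that the proportion of primes $\kp$ of norm at most $x$ whose Frobenius trace satisfies $|a_{\kp}|\geq(2g-\epsilon)\sqrt{\N\kp}$ is $O_A(\sqrt{\epsilon}\log(1/\epsilon))$, uniformly for $1/x\leq\epsilon\leq 1/2$. Thus the normalized traces have no atom at the Weil bound, as the generalized Sato--Tate conjecture predicts. The exponent of $\epsilon$ is optimal in every dimension, and the proof uses no automorphy. It follows that a fixed curve of positive genus attains the Weil--Serre bound at $O(x^{3/4})$ primes of norm at most $x$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

We bound the number of primes at which an abelian variety comes close to attaining Weil's bound. Let $F$ be a number field, and let $A/F$ be an abelian variety of dimension $g\geq1$. Let $\cP(x)$ be the set of prime ideals $\kp$ of good reduction with $\N\kp\leq x$, so that $\#\cP(x)\sim x/\log x$. We always write $q=\N\kp$. By Weil's theorem, the characteristic polynomial of the Frobenius endomorphism of $A$ modulo $\kp$ has the form
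\[
\prod_{i=1}^g(T-\alpha_i(\kp))(T-\overline{\alpha_i(\kp)}),\qquad \alpha_i(\kp)=\sqrt{q}\,e^{\sqrt{-1}\,\theta_i(\kp)},\qquad \theta_i(\kp)\in[0,\pi].
\]
Its trace $a_{\kp}=2\sqrt q\sum_{i=1}^g\cos\theta_i(\kp)$ therefore satisfies $|a_{\kp}|\leq 2g\sqrt q$.

The generalized Sato--Tate conjecture (see \cite[Chapter 8]{SerreNX} and \cite{FKRS}) asserts that the normalized Frobenius classes equidistribute in a certain compact subgroup of $\mathrm{USp}(2g)$ of positive dimension. The only elements of $\mathrm{USp}(2g)$ with trace $\pm2g$ are $\pm1$. The conjecture therefore predicts that
\begin{equation}
\label{eqn:prediction}
\lim_{\epsilon\to0^+}\limsup_{x\to\infty}\frac{\#\{\kp\in\cP(x)\colon |a_{\kp}|\geq(2g-\epsilon)\sqrt q\}}{\#\cP(x)}=0.
\end{equation}

The Sato--Tate conjecture is known for elliptic curves over totally real fields \cite{BGHT} and over CM fields \cite{ACC}. It is also known for abelian varieties with complex multiplication and for certain non-generic abelian surfaces (see \cite{Johansson}). These results rest on the potential automorphy of infinitely many $L$-functions attached to $A$. For a general $A$, even an elliptic curve over a complex cubic field, the $L$-function of $A$ itself is not known to continue to the edge of its half-plane of absolute convergence. As far as we know, it has not been ruled out in this generality that $|a_{\kp}|/\sqrt q$ tends to $2g$. We prove \eqref{eqn:prediction} for all $A$ and $F$, in a quantitative form.\footnote{All implied constants, and the positive constants $c_1$ and $c_2$, depend at most on $A$ and $F$.}

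\begin{theorem}
\label{thm:main}
Let $A$ be an abelian variety of dimension $g\geq1$ over a number field $F$, and let $r$ be an integer with $3g/4<r\leq g$. If $x\geq4$ and $x^{-1/2}\leq\delta\leq\frac12$, then the number of $\kp\in\cP(x)$ such that one of the intervals $[0,\delta]$ and $[\pi-\delta,\pi]$ contains at least $r$ of the angles $\theta_1(\kp),\ldots,\theta_g(\kp)$ is
\begin{equation}
\label{eqn:main_angles}
\ll\delta^{\frac{4r}{g}-3}\log\Big(\frac1\delta\Big)\frac{x}{\log x}.
\end{equation}
In particular, if $1/x\leq\epsilon\leq\frac12$, then
\begin{equation}
\label{eqn:main_trace}
\#\{\kp\in\cP(x)\colon|a_{\kp}|\geq(2g-\epsilon)\sqrt q\}\ll\sqrt{\epsilon}\log\Big(\frac1\epsilon\Big)\frac{x}{\log x}.
\end{equation}
\end{theorem}

For comparison, we recall an effective form of the Sato--Tate law due to Thorner. It depends on the automorphy of all symmetric powers, proved by Newton and Thorne \cite{NT}.

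\begin{theorem}[{\cite{Thorner}}]
\label{thm:Thorner}
Let $A/\Q$ be an elliptic curve without complex multiplication. If $I\subseteq[0,\pi]$ is an interval and $x\geq16$, then
\[
\#\{p\in\cP(x)\colon\theta_1(p)\in I\}=\Big(\frac2\pi\int_I\sin^2\theta\,d\theta+O\Big(\frac{\log\log x}{\sqrt{\log x}}\Big)\Big)\frac{x}{\log x}.
\]
\end{theorem}

Theorem \ref{thm:main} goes beyond results of this type in two ways. First, it places no condition on the dimension, the endomorphism ring, or the base field. Second, it saves a power of $x$ when $\delta$ is a negative power of $x$, whereas Theorem \ref{thm:Thorner} never saves more than $\sqrt{\log x}$. On the other hand, Theorem \ref{thm:main} is only an upper bound at the two endpoints, and it does not imply equidistribution.

\begin{remark}
The exponent $\frac12$ in \eqref{eqn:main_trace} cannot be increased for any $g$. Let $A=E^g$, where $E/\Q$ is an elliptic curve with complex multiplication. By the theorems of Deuring and Hecke, half of the primes are ordinary for $E$, and their angles are uniformly distributed in $[0,\pi]$. The primes counted in \eqref{eqn:main_trace} then have density $\frac1\pi\arccos(1-\frac{\epsilon}{2g})\geq\frac1\pi\sqrt{\epsilon/g}$. For a particular $A$ the density can be smaller. In Theorem \ref{thm:Thorner}, it has order $\epsilon^{3/2}$.
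\end{remark}

The proof compares Frobenius with multiplication by an integer. If the eigenvalues of Frobenius at $\kp$ are close to an integer $n$, then the endomorphism $[n]-\Fr$ has small degree, yet it agrees with $[n]$ to order $q$ at the origin. This forces a high power of $\kp$ to divide a determinant built from the Taylor expansion of $[n]$. The determinant does not depend on $\kp$, so its size limits the number of such primes. The argument resembles Chebyshev's estimate for the primes that divide a binomial coefficient.

The tools come from transcendence theory. Interpolation determinants are due to Laurent \cite{Laurent}, and ours is nonzero by Philippon's multiplicity estimate \cite{Philippon}. Frobenius congruences at many primes are central to the work of Dobrowolski \cite{Dobrowolski}. The Chudnovskys \cite{Chudnovsky} and Bost \cite{Bost} proved isogeny theorems by studying formal subgroups of a product of abelian varieties at all places at once. For a recent use of a determinant to constrain a set of primes, see Bachmann's work on non-Wieferich primes \cite{Bachmann}.

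Section \ref{sec:applications} contains applications to extremal primes, Frobenius discriminants, and Hasse--Weil $L$-functions. In Section \ref{sec:zeros}, we prove a multiplicity estimate that is uniform in $n$. We prove Theorem \ref{thm:main} in Section \ref{sec:proof}, and we deduce the applications in Section \ref{sec:final}.

\section{Applications}
\label{sec:applications}

We begin with a local version of Theorem \ref{thm:main}. The bound does not depend on the center of the disc.

\begin{theorem}
\label{thm:disc}
Let $\xi\in\R$ and $R\geq1$. The number of primes $\kp$ of good reduction such that $|\alpha_i(\kp)-\xi|\leq R$ for all $1\leq i\leq g$ is $O(R^2)$.
\end{theorem}

Serre \cite{Serre83} refined Weil's bound to $|a_{\kp}|\leq g\lfloor2\sqrt q\rfloor$. The difference between the two sides is called the {\it defect}. When $g=1$, the primes of defect zero are called {\it extremal}.

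\begin{theorem}
\label{thm:extremal}
If $x\geq1$ and $d\geq0$, then
\[
\#\{\kp\in\cP(x)\colon|a_{\kp}|\geq g\lfloor2\sqrt q\rfloor-d\}\ll(d+1)^{1/2}x^{3/4}.
\]
In particular, if $A$ is the Jacobian of a smooth projective curve $X/F$ of genus $g\geq1$, then $\#X(\F_q)=q+1\pm g\lfloor2\sqrt q\rfloor$ for only $O(x^{3/4})$ primes of norm at most $x$ at which $X$ has good reduction.
\end{theorem}

For an elliptic curve over $\Q$ without complex multiplication, Gafni, Thorner, and Wong \cite{GTW} proved that there are $O(x(\log\log x)^2/(\log x)^2)$ extremal primes up to $x$. David, Gafni, Malik, Prabhu, and Turnage-Butterbaugh \cite{DGMPT} obtained $O(x^{1/2})$ under the Riemann hypothesis for the symmetric power $L$-functions. For curves with complex multiplication, James and Pollack \cite{JP} proved that the count has order $x^{3/4}/\log x$. The exponent in Theorem \ref{thm:extremal} is therefore optimal.

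\begin{remark}
When $g=1$ and $A$ has no complex multiplication, one can also approach extremal primes through Hilbert class polynomials, as in the upper bound for supersingular primes in \cite{Elkies}. That approach treats Frobenius discriminants of size at most about $x^{2/3}$, so it does not bear on \eqref{eqn:prediction}.
\end{remark}

Next, we show that the Frobenius discriminant of an elliptic curve almost always has the largest possible order of magnitude.

\begin{theorem}
\label{thm:discriminant}
Let $A$ be an elliptic curve over a number field, and let $w$ be a positive function with $w(q)\to\infty$ as $q\to\infty$. Then
\[
4q-a_{\kp}^2\geq q/w(q)
\]
for a set of primes $\kp$ of density one. Moreover, along a set of primes of density one, the $\F_q$-isogeny class of $A$ modulo $\kp$ consists of $q^{1/2+o(1)}$ isomorphism classes.
\end{theorem}

Finally, consider the Euler product over the primes of good reduction
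\[
L(s,A)=\prod_{\kp}\prod_{i=1}^g(1-\alpha_i(\kp)q^{-s})^{-1}(1-\overline{\alpha_i(\kp)}q^{-s})^{-1},\qquad\mathrm{Re}(s)>\tfrac32.
\]
Weil's bound gives \eqref{eqn:Lbound} below with $\kappa=0$. We improve the exponent without assuming any analytic continuation.

\begin{theorem}
\label{thm:L}
There exists $\kappa=\kappa(A,F)>0$ such that, for all sufficiently large $x$,
\begin{equation}
\label{eqn:mean}
\sum_{\kp\in\cP(x)}\frac{|a_{\kp}|}{\sqrt q}\leq(2g-\kappa)\frac{x}{\log x}.
\end{equation}
If $\sigma=\mathrm{Re}(s)\in(\frac32,2]$, then
\begin{equation}
\label{eqn:Lbound}
(\sigma-\tfrac32)^{2g-\kappa}\ll|L(s,A)|\ll(\sigma-\tfrac32)^{-(2g-\kappa)}.
\end{equation}
\end{theorem}

\section{Zeros of sections along the graph of $[n]$}
\label{sec:zeros}

Fix a very ample line bundle $\mathcal L$ on $A$, defined over $F$, for which the associated embedding is projectively normal. A large power of any ample line bundle will do. Put $\chi=h^0(A,\mathcal L)\geq2$, so that $h^0(A,\mathcal L^k)=\chi k^g$ for $k\geq1$. Choose an $F$-basis $X_0,\ldots,X_m$ of $H^0(A,\mathcal L)$ such that $X_0(0)\neq0$ and $X_i(0)=0$ for $i\geq1$. Put $u_i=X_i/X_0$. After reordering, we may assume that $u_1,\ldots,u_g$ are local parameters at the origin.

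Given an embedding of $F$ in $\CC$, the exponential map $\Lie A\to A(\CC)\subseteq\mathbb P^m(\CC)$ is given by entire theta functions $\vartheta=(\vartheta_0,\ldots,\vartheta_m)$. We normalize them so that $\vartheta_0(0)=1$. If $\|\cdot\|$ is the norm on $\Lie A$ attached to the Hermitian Riemann form of $\mathcal L$, then
\begin{equation}
\label{eqn:theta}
|\vartheta_i(z)|\leq\exp(O(1+\|z\|^2)).
\end{equation}
This follows from the transformation law of theta functions \cite[Section 3]{Mumford}. For the rest of this section, we fix one embedding and work over $\CC$.

Let $k,j\geq1$ and $n$ be integers. Every section of $\mathcal L^k\boxtimes\mathcal L^j$ on $A\times A$ is represented by a bihomogeneous polynomial $P$ of bidegree $(k,j)$. Define
\[
\Phi_P(z)=P(\vartheta(z),\vartheta(nz)),\qquad W_n=\{(z,nz)\colon z\in\Lie A\}.
\]
For an abelian subvariety $H\subseteq A\times A$, possibly zero, define
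\[
b(H)=\dim(W_n\cap\Lie H),\qquad\chi_{k,j}(H)=h^0(H,(\mathcal L^k\boxtimes\mathcal L^j)|_H).
\]
We use the following case of Philippon's multiplicity estimate.

\begin{theorem}[{\cite[Th\'eor\`eme 2.1]{Philippon}}]
\label{thm:Philippon}
There exists an integer $c_1\geq1$, independent of $k$, $j$, and $n$, with the following property. Let $T\geq0$ be an integer, and let $P$ be a nonzero section of $\mathcal L^k\boxtimes\mathcal L^j$. If $\Phi_P$ vanishes to order at least $2gT+1$ at $z=0$, then there is an abelian subvariety $H\neq A\times A$ such that
\[
\binom{T+g-b(H)}{g-b(H)}\chi_{k,j}(H)\leq c_1(kj)^g.
\]
\end{theorem}

This is Philippon's theorem for the group $A\times A$, the analytic subgroup $\exp W_n$, and the finite set $\Sigma=\{0\}$. His statement uses the degree of $H$ with respect to $\mathcal L^k\boxtimes\mathcal L^j$, which equals $(\dim H)!\,\chi_{k,j}(H)$. To exclude every possible $H$, we need a lower bound for this quantity.

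\begin{lemma}
\label{lem:subvariety}
Let $n^2\geq k$, and let $H\subseteq A\times A$ be an abelian subvariety. Then $\chi_{k,j}(H)\geq(kj)^{b(H)}$. If $b(H)=g$ and $H\neq A\times A$, then $\chi_{k,j}(H)\geq(kj)^gn^2/k$.
\end{lemma}

\begin{proof}
By the Riemann--Roch theorem, the dimension of the space of sections of an ample line bundle on a complex abelian variety equals the volume of the variety in the metric given by the Riemann form. Thus $\chi_{k,j}(H)$ is the volume of $H$ in the metric $k\|z\|^2+j\|y\|^2$. Likewise, every abelian subvariety of $A$ has volume at least $1$ in the metric $\|\cdot\|^2$.

Write $b=b(H)$. Let $H_1\subseteq A$ be the image of $H$ under the first projection, and put $h=\dim H_1\geq b$. Let $Y=\{y\colon(0,y)\in\Lie H\}$ and $e=\dim Y$. There is a unique linear map $\varphi\colon\Lie H_1\to Y^{\perp}$ such that
\[
\Lie H=\{(z,\varphi z+y)\colon z\in\Lie H_1,\ y\in Y\}.
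\]
In these coordinates, the metric is $k\|z\|^2+j\|\varphi z\|^2+j\|y\|^2$. Each fiber of $H\to H_1$ has volume at least $j^e$. Integrating over $H_1$, we find that
\[
\chi_{k,j}(H)\geq j^e\det(k+j\varphi^*\varphi).
\]
The space $Z=\{z\colon(z,nz)\in\Lie H\}$ has dimension $b$, and $\varphi z=nz$ for $z\in Z\cap Y^{\perp}$. This intersection has dimension at least $\ell=\max\{b-e,0\}$. By the min-max principle, at least $\ell$ eigenvalues of $\varphi^*\varphi$ are at least $n^2$. Since $e+\ell\geq b$ and $h\geq b$, it follows that
\[
\chi_{k,j}(H)\geq j^ek^{h-\ell}(jn^2)^{\ell}\geq(kj)^b(n^2/k)^{\ell}.
\]
This proves the first claim. If $b=g$, then $h=g$ and $\dim H=g+e$. If also $H\neq A\times A$, then $e<g$, so $\ell\geq1$.
\end{proof}

\begin{corollary}
\label{cor:multiplicity}
Let $c_2=2g(g!\,c_1+1)$. If $n^2\geq c_2k$ and $P$ is a nonzero section of $\mathcal L^k\boxtimes\mathcal L^j$, then $\Phi_P$ is not identically zero, and its order of vanishing at $z=0$ is at most $c_2kj$.
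\end{corollary}

\begin{proof}
Suppose otherwise. Apply Theorem \ref{thm:Philippon} with $T=(g!\,c_1+1)kj$, and write $b=b(H)$. If $b=g$, then Lemma \ref{lem:subvariety} gives $\chi_{k,j}(H)\geq c_2(kj)^g>c_1(kj)^g$. If $b<g$, then it gives
\[
\binom{T+g-b}{g-b}\chi_{k,j}(H)\geq\frac{T^{g-b}}{g!}(kj)^b>c_1(kj)^g.
\]
Both cases contradict Theorem \ref{thm:Philippon}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

\subsection{Preliminaries}

Choose an integer $M\geq1$ such that $A$ extends to an abelian scheme in $\mathbb P^m$ over $\OF[1/M]$, and such that $u_1,\ldots,u_g$ are formal coordinates along its zero section. We first remove the denominators at the primes dividing $M$, for all $n$ at once.

\begin{lemma}
\label{lem:integral}
There is a power $D$ of $M$ with the following property. In the coordinates $t=(t_1,\ldots,t_g)$, where $t_i=u_i/D$, the expansions $u_1(t),\ldots,u_m(t)$, the formal group law, and the series $[n](t)$ for all $n\in\Z$ have coefficients in $\OF$.
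\end{lemma}

\begin{proof}
In the coordinates $u_1,\ldots,u_g$, consider the finitely many power series that give $u_1,\ldots,u_m$, the group law, and the inverse. They have coefficients in $\OF[1/M]$ and no constant terms. The linear terms of the group law and of the inverse are integral. By the implicit function theorem, each series converges near the origin over $F_v$ for every place $v\mid M$. Hence there is a power $D_0$ of $M$ such that every coefficient in degree $d\geq1$ lies in $D_0^{-d}\OF$.

Take $D=D_0^2$. The change of coordinates multiplies the coefficients in degree $d$ of $u_i$ by $D^d$, and those of the group law and the inverse by $D^{d-1}$. All of them become integral, since $2(d-1)\geq d$ for $d\geq2$. The series $[n](t)$ are obtained from the group law and the inverse by composition.
\end{proof}

Let $n\in\Z$ and integers $k,j\geq1$ satisfy
\begin{equation}
\label{eqn:range}
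n^2\geq c_2k.
\end{equation}
Since $c_2\geq4$, we have $\log(n^2/k)\geq1$. Put $N=\chi^2(kj)^g$. By projective normality, we may choose monomials $P_1,\ldots,P_N$ of bidegree $(k,j)$ that form a basis of $H^0(A\times A,\mathcal L^k\boxtimes\mathcal L^j)$. With $u(t)=(1,u_1(t),\ldots,u_m(t))$, define
\[
f_b(t)=P_b\big(u(t),u([n](t))\big)\in\OF[[t]],\qquad1\leq b\leq N.
\]
For a multi-index $\mu$ of total degree $|\mu|$, we write $[t^{\mu}]f$ for the coefficient of $t^{\mu}$ in $f$.

\begin{lemma}
\label{lem:determinant}
There are multi-indices $\mu_1,\ldots,\mu_N$ with $|\mu_a|\leq c_2kj$ such that
\[
\Delta=\det\big([t^{\mu_a}]f_b\big)_{1\leq a,b\leq N}
\]
is a nonzero element of $\OF$, and such that for every embedding $\tau\colon F\to\CC$ and every $U\in\CC[[t]]$ with $U(0)=1$, we have
\begin{equation}
\label{eqn:invariance}
\tau(\Delta)=\det\big([t^{\mu_a}](U\cdot\tau(f_b))\big)_{1\leq a,b\leq N}.
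\end{equation}
\end{lemma}

\begin{proof}
Under a complex embedding, $t$ and $z$ are two systems of analytic coordinates at the origin, and $f_b$ is the Taylor series of $\Phi_{P_b}(z)\vartheta_0(z)^{-k}\vartheta_0(nz)^{-j}$. By Corollary \ref{cor:multiplicity}, every nontrivial linear combination of the $f_b$ has a nonzero term of degree at most $c_2kj$.

Order the monomials in $t$ by total degree, breaking ties lexicographically. Call the least nonzero term of a series its initial term. By Gaussian elimination, there is a matrix $B\in\mathrm{GL}_N(F)$ such that the entries of $(\tilde f_1,\ldots,\tilde f_N)=(f_1,\ldots,f_N)B$ have strictly increasing initial terms $t^{\mu_1},\ldots,t^{\mu_N}$, each with coefficient $1$. We have $|\mu_a|\leq c_2kj$. Multiplication by $U$ does not change initial terms, so the matrix $([t^{\mu_a}](U\cdot\tau(\tilde f_b)))$ is triangular with diagonal entries $1$. The right-hand side of \eqref{eqn:invariance} therefore equals $\tau(\det B)^{-1}$ for every $U$, including $U=1$.
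\end{proof}

\subsection{Estimating the determinant}

We estimate $\Delta$ first at the archimedean places and then at the finite places.

\begin{lemma}
\label{lem:archimedean}
For every embedding $\tau\colon F\to\CC$, we have
\[
|\tau(\Delta)|\leq\exp\big(O(Nkj\log(n^2/k))\big).
\]
\end{lemma}

\begin{proof}
We use the theta functions attached to $\tau$. There is a $\rho_0\in(0,1]$, independent of $k$, $j$, and $n$, such that the change of coordinates $z=z(t)$ and the functions $u_i(t)$ are holomorphic near the polydisc $\max_i|t_i|\leq\rho_0$. We may assume that $|u_i(t)|\leq1$ and $\|z(t)\|\ll\max_i|t_i|$ on this polydisc.

Apply \eqref{eqn:invariance} with $U(t)=\vartheta_0(nz(t))^j$. This choice clears the poles that come from the second factor, since
\[
U(t)\,\tau(f_b)(t)=P_b\big(u(t),\vartheta(nz(t))\big)
\]
is holomorphic on the whole polydisc. Put $\rho=\rho_0\sqrt k/|n|\leq\rho_0$. If $\max_i|t_i|\leq\rho$, then $\|nz(t)\|\ll\sqrt k$. Since $P_b$ is a monomial of bidegree $(k,j)$, the bound \eqref{eqn:theta} shows that $|U\cdot\tau(f_b)|\leq\exp(O(kj))$ there. By Cauchy's inequality, each entry of the matrix in \eqref{eqn:invariance} has modulus at most
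\[
\rho^{-c_2kj}\exp(O(kj))\leq\exp\big(O(kj\log(n^2/k))\big).
\]
The determinant is a sum of $N!$ products of $N$ entries, and $\log N!\leq N\log N\ll Nkj$.
\end{proof}

Let $\mathcal S(n,k,j)$ be the set of primes $\kp\nmid M$ such that
\begin{equation}
\label{eqn:S}
q>c_2kj\qquad\text{and}\qquad\prod_{i=1}^g\Big(\frac1j+\frac{|n-\alpha_i(\kp)|^2}{k}\Big)\leq1.
\end{equation}

\begin{lemma}
\label{lem:finite}
If $\kp\in\mathcal S(n,k,j)$, then $\operatorname{ord}_{\kp}\Delta\geq N/2$.
\end{lemma}

\begin{proof}
Let $A_{\kp}/\F_q$ be the reduction of $A$. We keep the notation $\mathcal L$, $X_i$, and $u$ for the reduced objects. Let $\Fr$ be the Frobenius endomorphism of $A_{\kp}$, and put
\[
\psi=[n]-\Fr,\qquad\mathcal M=\mathcal L^k\otimes\psi^*\mathcal L^j.
\]
On the formal group, $\Fr$ is given by $t\mapsto(t_1^q,\ldots,t_g^q)$. Thus $\psi(t)$ and $[n](t)$ agree in all degrees less than $q$. In these degrees, the reduction of $f_b$ modulo $\kp$ agrees with $P_b(u(t),u(\psi(t)))$. The latter series is the expansion at the origin of $s_b/s_0$, where
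\[
s_b=(\mathrm{id},\psi)^*P_b\in H^0(A_{\kp},\mathcal M),\qquad s_0=X_0^k\otimes\psi^*X_0^j.
\]
Since $|\mu_a|\leq c_2kj<q$, every column of the reduced matrix $([t^{\mu_a}]f_b\bmod\kp)$ lies in the image of the linear map
\[
H^0(A_{\kp},\mathcal M)\to\F_q^N,\qquad s\mapsto\big([t^{\mu_a}](s/s_0)\big)_{1\leq a\leq N}.
\]
The reduced matrix therefore has rank at most $h^0(A_{\kp},\mathcal M)$.

We now compute this dimension. The bundle $\mathcal M$ is ample, because $\mathcal L^k$ is ample and $\psi^*\mathcal L^j$ is globally generated. Write $\phi_{\mathcal L}$ and $\phi_{\mathcal M}$ for the associated polarizations, and write $\dagger$ for the Rosati involution attached to $\mathcal L$. Then
\[
\phi_{\mathcal M}=k\phi_{\mathcal L}+j\psi^{\vee}\phi_{\mathcal L}\psi=\phi_{\mathcal L}\circ(k+j\psi^{\dagger}\psi).
\]
Since $\Fr^{\dagger}\Fr=q$ (see \cite[Section 21]{Mumford}), we have $\psi^{\dagger}\psi=(n-q\Fr^{-1})(n-\Fr)$. The characteristic roots of this endomorphism are the numbers $|n-\alpha_i(\kp)|^2$ for $1\leq i\leq g$, each taken twice. By the Riemann--Roch and vanishing theorems \cite[Section 16]{Mumford}, we have $\deg\phi_{\mathcal M}=h^0(A_{\kp},\mathcal M)^2$ and $\deg\phi_{\mathcal L}=\chi^2$. It follows from \eqref{eqn:S} and $\chi\geq2$ that
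\[
h^0(A_{\kp},\mathcal M)=\chi\prod_{i=1}^g\big(k+j|n-\alpha_i(\kp)|^2\big)\leq\chi(kj)^g\leq\frac N2.
\]
Thus at least $N/2$ elementary divisors of $([t^{\mu_a}]f_b)$ over the localization of $\OF$ at $\kp$ are divisible by $\kp$.
\end{proof}

\begin{proposition}
\label{prop:key}
If $n\in\Z$ and integers $k,j\geq1$ satisfy \eqref{eqn:range}, then
\[
\sum_{\kp\in\mathcal S(n,k,j)}\log q\ll kj\log(n^2/k).
\]
\end{proposition}

\begin{proof}
Since $\Delta$ is a nonzero algebraic integer, Lemma \ref{lem:finite} gives
\[
\frac N2\sum_{\kp\in\mathcal S(n,k,j)}\log q\leq\log|\N_{F/\Q}\Delta|=\sum_{\tau\colon F\to\CC}\log|\tau(\Delta)|.
\]
Now apply Lemma \ref{lem:archimedean} and divide by $N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put $\eta=(g-r)/g$, so that
\[
1-4\eta=\frac{4r}{g}-3\geq\frac1g.
\]
Since $\#\cP(x)\ll x/\log x$, we may assume that $\delta\leq\frac14$ and $242c_2\delta^{1/g}\leq\frac14$. Define
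\[
R=\delta\sqrt x\geq1,\qquad j=\lceil10\delta^{-2\eta}\rceil,\qquad k=\lceil jR^2\rceil.
\]
Then $j\leq11\delta^{-2\eta}$ and $k\leq2jR^2$, so
\begin{equation}
\label{eqn:kj}
kj\leq242\delta^{2-4\eta}x,\qquad c_2kj\leq\delta x/4.
\end{equation}

Since $\delta x\geq\sqrt x$, there are $O(\delta x/\log x)$ primes with $q\leq\delta x$ or $\kp\mid M$. This contribution is acceptable in \eqref{eqn:main_angles}. Let $\kp\nmid M$ satisfy $\delta x<q\leq x$, and suppose that at least $r$ of its angles lie in $[0,\delta]$ or that at least $r$ lie in $[\pi-\delta,\pi]$. Put $\xi=\sqrt q$ in the first case and $\xi=-\sqrt q$ in the second. Then $|\alpha_i(\kp)-\xi|\leq\delta\sqrt q\leq R$ for at least $r$ indices $i$.

Let $n$ be a multiple of $\lceil R\rceil$ nearest to $\xi$. Then $|n-\xi|\leq R$, and so
\begin{equation}
\label{eqn:n}
\tfrac12\sqrt{\delta x}\leq|n|\leq2\sqrt x.
\end{equation}
By \eqref{eqn:kj}, every $n$ in the range \eqref{eqn:n} satisfies \eqref{eqn:range}, and $q>c_2kj$. We have $|n-\alpha_i(\kp)|\leq2R$ for at least $r$ indices, and $|n-\alpha_i(\kp)|\leq3\sqrt x=3R/\delta$ for every index. Since $k\geq jR^2$, it follows that
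\[
\prod_{i=1}^g\Big(\frac1j+\frac{|n-\alpha_i(\kp)|^2}{k}\Big)\leq\Big(\frac5j\Big)^r\Big(\frac{10}{j\delta^2}\Big)^{g-r}\leq\Big(\frac{10\delta^{-2\eta}}{j}\Big)^g\leq1.
\]
Hence $\kp\in\mathcal S(n,k,j)$.

At most $4/\delta$ multiples $n$ of $\lceil R\rceil$ satisfy \eqref{eqn:n}, and each of them has $n^2/k\leq4/\delta^2$. Also, $\log q\geq\frac12\log x$. By Proposition \ref{prop:key} and \eqref{eqn:kj}, the number of primes under consideration is
\[
\ll\frac1\delta\cdot\frac{kj\log(1/\delta)}{\log x}\ll\delta^{1-4\eta}\log\Big(\frac1\delta\Big)\frac{x}{\log x}.
\]
This proves \eqref{eqn:main_angles}.

If $a_{\kp}\geq(2g-\epsilon)\sqrt q$, then
\[
\frac4{\pi^2}\sum_{i=1}^g\theta_i(\kp)^2\leq\sum_{i=1}^g(2-2\cos\theta_i(\kp))\leq\epsilon.
\]
Thus all $g$ angles lie in $[0,\delta]$, where $\delta=\frac\pi2\sqrt\epsilon\geq x^{-1/2}$. Likewise, if $a_{\kp}\leq-(2g-\epsilon)\sqrt q$, then they all lie in $[\pi-\delta,\pi]$. If $\delta\leq\frac12$, then \eqref{eqn:main_trace} follows from \eqref{eqn:main_angles} with $r=g$. Otherwise $\pi^{-2}<\epsilon\leq\frac12$, and \eqref{eqn:main_trace} follows from $\#\cP(x)\ll x/\log x$.\qed

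\section{Proofs of the applications}
\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
If $|\xi|\leq(1+5\sqrt{c_2})R$, then each prime in question has $q\leq(|\xi|+R)^2\ll R^2$, and there are $O(R^2)$ such primes. Otherwise, let $n$ be an integer nearest to $\xi$, and put $j=2$ and $k=\lceil8R^2\rceil\leq9R^2$. Both $n^2$ and $q$ are at least
\[
(|\xi|-R)^2>25c_2R^2>c_2kj.
\]
Since $|n-\alpha_i(\kp)|\leq2R$, each factor in \eqref{eqn:S} is at most $1$. Apart from the $O(1)$ divisors of $M$, the primes in question therefore lie in $\mathcal S(n,k,j)$. Moreover, $|n|\leq|\xi|+R\leq2(|\xi|-R)$, so $q\geq n^2/4\geq n^2/k$. By Proposition \ref{prop:key}, there are $O(kj)=O(R^2)$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extremal}]
Put $R=(g+d)^{1/2}x^{1/4}\geq1$. We must prove the bound $O(R\sqrt x)$, so we may assume that $R\leq\sqrt x$. If $\kp\in\cP(x)$ has defect at most $d$, then for one choice of sign,
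\[
\sum_{i=1}^g|\alpha_i(\kp)\mp\sqrt q|^2=\sqrt q\,(2g\sqrt q-|a_{\kp}|)\leq(g+d)\sqrt q\leq R^2.
\]
Hence all of the $\alpha_i(\kp)$ lie within $2R$ of a single $\xi\in R\Z$ with $|\xi|\leq\sqrt x$. There are $O(\sqrt x/R)$ choices of $\xi$, and each accounts for $O(R^2)$ primes by Theorem \ref{thm:disc}. The statement about curves follows from the identity $\#X(\F_q)=q+1-a_{\kp}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discriminant}]
If $4q-a_{\kp}^2<q/w(q)$, then
\[
2-\frac{|a_{\kp}|}{\sqrt q}\leq\frac{4q-a_{\kp}^2}{2q}<\frac1{2w(q)}.
\]
For each fixed $\epsilon\in(0,\frac12]$, all but finitely many of these primes satisfy $|a_{\kp}|\geq(2-\epsilon)\sqrt q$. By \eqref{eqn:main_trace}, their upper density is $O(\sqrt\epsilon\log(1/\epsilon))$. Letting $\epsilon\to0$ proves the first claim.

For the second claim, take $w(q)=\log q$. We may assume that $q$ is a prime greater than $3$, since this discards a set of density zero. By Deuring's theorem \cite[Theorem 4.6]{Schoof}, the number of $\F_q$-isomorphism classes in the isogeny class is the Kronecker class number of discriminant $a_{\kp}^2-4q$. By the class number formula and Siegel's theorem, this is $(4q-a_{\kp}^2)^{1/2+o(1)}=q^{1/2+o(1)}$.
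\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L}]
By \eqref{eqn:main_trace}, we may fix $\epsilon\in(0,\frac12]$ such that, for all large $x$, at least half of the primes in $\cP(x)$ satisfy $|a_{\kp}|\leq(2g-\epsilon)\sqrt q$. We use Weil's bound for the others. The sum in \eqref{eqn:mean} is then at most $(2g-\epsilon/2)\#\cP(x)$, which proves \eqref{eqn:mean} with $\kappa=\epsilon/4$.

In $\log L(s,A)$, the higher prime powers contribute $O(\sum_{\kp}q^{-2})=O(1)$. By \eqref{eqn:mean} and partial summation,
\[
\big|\log|L(s,A)|\big|\leq\sum_{\kp}\frac{|a_{\kp}|}{q^{\sigma}}+O(1)\leq(2g-\kappa)\log\frac1{\sigma-\frac32}+O(1).
\]
Exponentiating gives \eqref{eqn:Lbound}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACC}
P.~B. Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~V. Le~Hung, J.~Newton, P.~Scholze, R.~Taylor, and J.~A. Thorne.
Potential automorphy over CM fields.
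{\em Ann. of Math. (2)}, 197:897--1113, 2023.

\bibitem{Bachmann}
Bachmann.
There are infinitely many non-Wolstenholme and non-Wieferich primes.
Preprint, arXiv:2612.09531, 2026.

\bibitem{BGHT}
T.~Barnet-Lamb, D.~Geraghty, M.~Harris, and R.~Taylor.
A family of Calabi--Yau varieties and potential automorphy II.
{\em Publ. Res. Inst. Math. Sci.}, 47:29--98, 2011.

\bibitem{Bost}
J.-B. Bost.
Algebraic leaves of algebraic foliations over number fields.
{\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 93:161--221, 2001.

\bibitem{Chudnovsky}
D.~V. Chudnovsky and G.~V. Chudnovsky.
Pad\'e approximations and Diophantine geometry.
{\em Proc. Nat. Acad. Sci. U.S.A.}, 82:2212--2216, 1985.

\bibitem{DGMPT}
C.~David, A.~Gafni, A.~Malik, N.~Prabhu, and C.~L. Turnage-Butterbaugh.
Extremal primes for elliptic curves without complex multiplication.
{\em Proc. Amer. Math. Soc.}, 148:929--943, 2020.

\bibitem{Dobrowolski}
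E.~Dobrowolski.
On a question of Lehmer and the number of irreducible factors of a polynomial.
{\em Acta Arith.}, 34:391--401, 1979.

\bibitem{Elkies}
N.~D. Elkies.
Distribution of supersingular primes.
{\em Ast\'erisque}, 198--200:127--132, 1991.

\bibitem{FKRS}
F.~Fit\'e, K.~S. Kedlaya, V.~Rotger, and A.~V. Sutherland.
Sato--Tate distributions and Galois endomorphism modules in genus 2.
{\em Compos. Math.}, 148:1390--1442, 2012.

\bibitem{GTW}
A.~Gafni, J.~Thorner, and P.-J. Wong.
Almost all primes satisfy the Atkin--Serre conjecture and are not extremal.
{\em Res. Number Theory}, 7, Paper No.~31, 2021.

\bibitem{JP}
K.~James and P.~Pollack.
Extremal primes for elliptic curves with complex multiplication.
{\em J. Number Theory}, 172:383--391, 2017.

\bibitem{Johansson}
C.~Johansson.
On the Sato--Tate conjecture for non-generic abelian surfaces.
{\em Trans. Amer. Math. Soc.}, 369:6303--6325, 2017.
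With an appendix by F.~Fit\'e.

\bibitem{Laurent}
M.~Laurent.
Sur quelques r\'esultats r\'ecents de transcendance.
{\em Ast\'erisque}, 198--200:209--230, 1991.

\bibitem{Mumford}
D.~Mumford.
{\em Abelian varieties}.
Oxford University Press, London, 1970.

\bibitem{NT}
J.~Newton and J.~A. Thorne.
Symmetric power functoriality for holomorphic modular forms, I and II.
{\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 134:1--116 and 117--152, 2021.

\bibitem{Philippon}
P.~Philippon.
Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs.
{\em Bull. Soc. Math. France}, 114:355--383, 1986.
Errata et addenda, 115:397--398, 1987.

\bibitem{Schoof}
R.~Schoof.
Nonsingular plane cubic curves over finite fields.
{\em J. Combin. Theory Ser. A}, 46:183--211, 1987.

\bibitem{Serre83}
J.-P. Serre.
Sur le nombre des points rationnels d'une courbe alg\'ebrique sur un corps fini.
{\em C. R. Acad. Sci. Paris S\'er. I Math.}, 296:397--402, 1983.

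\bibitem{SerreNX}
J.-P. Serre.
{\em Lectures on $N_X(p)$}.
CRC Press, Boca Raton, FL, 2012.

\bibitem{Thorner}
J.~Thorner.
Effective forms of the Sato--Tate conjecture.
{\em Res. Math. Sci.}, 8, Paper No.~4, 2021.

\end{thebibliography}

\end{document}
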